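# Persistence and permanence of mass-action systems: a sharp tropical criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feliu proved that bounded trajectories of positively transverse reaction networks have no boundary ω-limit points. We obtain the same conclusion from a strictly weaker hypothesis: the endotactic inequality is required only in the nonnegative directions of the tropicalization of the compatibility class. Rate coefficients may vary in time, and the lower bounds are uniform. We prove matching criteria for the survival of individual species, for boundedness and for permanence. In particular, we prove the extended permanence conjecture of Craciun, Nazarov and Pantea in every dimension. Each criterion is also necessary if the conclusion is required to survive the addition of catalysts and reversible reactions. The main tool is a piecewise affine potential on the whole positive orthant that has only finitely many gradients.

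## 1. Introduction

### 1.1 Setting

A *network* $G$ is a finite nonempty set of reactions $y\to y'$ between distinct complexes $y,y'\in\mathbb R^n$. It is an *integer network* if all complexes lie in $\mathbb Z^n_{\ge0}$, which is the usual mass-action setting. For $K\ge1$, a *$K$-system* of $G$ is an equation

$$\dot x=f(t,x)=\sum_{y\to y'\in G}\kappa_{y\to y'}(t)\,x^y\,(y'-y)$$

with measurable coefficients $\kappa_{y\to y'}(t)\in[1/K,K]$.

A *trajectory* is a maximal solution $x:[0,T)\to\mathbb R^n_{>0}$. Its *ω-limit points* are its limit points in $\mathbb R^n_{\ge0}$ as $t\to T$. Bounded trajectories of integer networks have $T=\infty$. Each trajectory stays in a *class* $P=(x^0+S)\cap\mathbb R^n_{>0}$, where $x^0\in\mathbb R^n_{>0}$ and $S$ is the span of the vectors $y'-y$. A system is *permanent on $P$* if all trajectories in $P$ eventually remain in one compact subset of $P$.

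We write $\|\cdot\|$ for the maximum norm, $x_Z=(x_i)_{i\in Z}$, and $|x|=\sum_i x_i$ for a positive vector $x$. The *zero set* of $x$ is $\{i:x_i=0\}$.

**Definition.** A vector $a\in\mathbb R^n$ is *good* for $G$ if, for every reaction $y\to y'$ with $a\cdot y'<a\cdot y$, there is a reaction $z\to z'$ with

$$a\cdot z'>a\cdot z\qquad\text{and}\qquad a\cdot z<a\cdot y .$$

Otherwise $a$ is *bad*.

A network is *endotactic* if every $a$ is good, and *lower endotactic* if every $a\ge0$ is good. Weakly reversible networks are endotactic [6].

**Definition.** $\operatorname{Trop}(P)$ is the set of $a\in\mathbb R^n$ for which there are points $\xi(s)\in P$, $s\ge0$, with

$$\sup_{s\ge0}\|\log\xi(s)+sa\|<\infty. \tag{1}$$

Lemma 8 describes this set combinatorially. For integer networks, all hypotheses below reduce to finitely many linear feasibility problems.

### 1.2 Previous results

- Angeli, De Leenheer and Sontag [1] proved persistence of bounded trajectories when every siphon contains the support of a nonnegative conservation vector.
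- Craciun, Nazarov and Pantea [6] proved that endotactic $K$-systems with two species are permanent. Their *extended permanence conjecture* asserts this for any number of species.
- Pantea [14] proved persistence of bounded trajectories when $\dim S=2$, under a lower endotactic hypothesis. Gopalkrishnan, Miller and Shiu [9] proved permanence for strongly endotactic networks.
- Craciun's proof of the Global Attractor Conjecture [4] shows that bounded solutions of toric differential inclusions are persistent. By Craciun and Deshpande [5], this covers bounded trajectories of endotactic $K$-systems.
- Two OpenAI preprints [12, 13] prove boundedness, persistence and permanence for weakly reversible networks. An account of [12] is given in [11, §3.1].
- Feliu [8] proved that bounded trajectories of positively transverse integer networks with constant rates have no boundary ω-limit points. These networks need not be lower endotactic, and lower endotactic networks need not be positively transverse.

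The works from 2026 are preprints, and no proof below depends on their results.

### 1.3 New results

The first theorem makes no assumption on the network.

**Theorem 1.** *Let $x(t)$ be a trajectory in $P$ of a $K$-system of $G$.*

*(a) Suppose $x(t)$ is bounded and $Z\neq\varnothing$ is inclusion-maximal among the zero sets of its ω-limit points. Then $\operatorname{Trop}(P)$ contains a bad vector $a\ge0$ whose support is exactly $Z$.*

*(b) If $x(t)$ is unbounded, then $\operatorname{Trop}(P)$ contains a bad vector with a negative entry.*

**Theorem 2.** *There are constants $N=N(G)$ and $C=C(G,P)$ such that the following hold for every $K$-system of $G$.*

*(a) Suppose every $a\ge0$ in $\operatorname{Trop}(P)$ is good. Then every trajectory in $P$ with $\limsup\|x(t)\|\le M<\infty$ has $T=\infty$, and for all large $t$,*

$$x_i(t)\ge \big(C(K+M)\big)^{-N}\qquad(i=1,\dots,n).$$

*(b) Suppose every $a\in\operatorname{Trop}(P)$ is good. Then every trajectory in $P$ has $T=\infty$, and for all large $t$,*

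$$(CK)^{-N}\le x_i(t)\le (CK)^N\qquad(i=1,\dots,n).$$

Positively transverse networks satisfy the hypothesis of Theorem 2(a) in every class (Proposition 11). So do lower endotactic networks of any dimension. Section 6 gives a permanent network covered by Theorem 2 that belongs to neither family. Theorem 2(b) contains the extended permanence conjecture, which to our knowledge was open.

The hypotheses are optimal in the following sense. A *reversible extension* of $G$ is a network

$$\{y+b\to y'+b:\ y\to y'\in G\}\cup H,$$

where $b\in\mathbb Z^n_{\ge0}$ and $H$ is a finite, possibly empty, set of reversible pairs with reaction vectors in $S$. Adding the catalysts $b$ only multiplies the vector field of $G$ by $x^b$. A reversible extension has the same classes as $G$.

**Theorem 3.** *Let $a\in\operatorname{Trop}(P)$ be bad. Then some reversible extension of $G$, with constant rates, has a trajectory in $P$ along which*

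- *$x_i\to0$ if $a_i>0$,*
- *$x_i\to\infty$ if $a_i<0$,*
- *$\log x_i$ is bounded if $a_i=0$.*

*If $G$ is an integer network, the extension can be chosen to be one too.*

**Corollary 4.** *Fix $G$, $P$ and a nonempty set $J$ of species. In each row of the table, the vectors on the left are all good if and only if the property on the right holds for every $K$ and every $K$-system of every reversible extension of $G$.*

| Vectors $a\in\operatorname{Trop}(P)$ | Property in $P$ |
|---|---|
| $a\ge0$ | no bounded trajectory has a boundary ω-limit point |
| $a\ge0$ with $a_i>0$ for all $i\in J$ | bounded trajectories satisfy $\liminf\sum_{i\in J}x_i(t)>0$ |
| $a$ with a negative entry | all trajectories are bounded |
| all $a$ | permanence |

### 1.4 Method and credit

The use of maximal zero sets and of positive tropicalization comes from Feliu [8]. From [12], as presented in [11], we take the idea of constructing a piecewise affine function by induction on dimension: one works at a fixed size of the largest coordinate, and then joins the different sizes along a chain.

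The function in [12] is concave and is controlled on a box $[h,1/h]^n$. This suits trajectories that can be trapped in a box. In Theorem 1, however, some species must be controlled while others may die out arbitrarily fast. We therefore need a function on the whole orthant.

Gradients close to $-\log x$ do not suffice for this. For the network $X_2\to X_1+X_2$, $X_1+X_2\to X_1$, every strictly positive vector is good. Yet with unit rates the derivative of $\sum_i(x_i-x_i\log x_i)$ is $x_2(x_1\log x_2-\log x_1)$, which takes both signs arbitrarily near the origin.

Our construction gives up concavity and separates the gradient of each piece from its location. Finitely many gradients can then be reused at infinitely many scales.

## 2. A global potential with finitely many slopes

Let $B$ be a set of vectors. A function *has slopes in $B$ at $x$* if it is continuous on a neighbourhood of $x$ and, at each point of that neighbourhood, agrees with one of a fixed finite list of affine functions with gradients in $B$. This property is preserved by taking the maximum or minimum of two functions.

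**Theorem 5.** *Let $U=-U\subset\mathbb R^n\setminus\{0\}$ be finite. There are a finite set $A\subset\mathbb R^n$ and a number $N_0\ge1$ with the following property. For $L\ge2$, let $A_L(x)$ be the set of $a\in A$ such that, for all $u\in U$,*

$$u\cdot a>0\ \Rightarrow\ x^u<1/L,\qquad\quad u\cdot a=0\ \Rightarrow\ L^{-N_0}<x^u<L^{N_0}. \tag{2}$$

*Then for every $L\ge2$ there is a function $F:\mathbb R^n_{>0}\to\mathbb R$ that has slopes in $A_L(x)$ at every $x$.*

### 2.1 Definitions

For $Z\subseteq\{1,\dots,n\}$, exponents and slopes in $\mathbb R^Z$ are regarded as vectors of $\mathbb R^n$ by padding with zeros. Let $\mathbf 1_Z$ be the indicator vector of $Z$. Put $U_0=U$ and, as in Fourier–Motzkin elimination,

$$U_{k+1}=U_k\cup\big\{(v\cdot\mathbf 1_Z)u-(u\cdot \mathbf 1_Z)v:\ u,v\in U_k,\ Z\subseteq\{1,\dots,n\}\big\}.$$

For $\theta>0$, call $(r,a)\in\mathbb R^n\times\mathbb R^n$ a *$(k,\theta)$-pair* if, for every $u\in U_k$,

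$$\operatorname{sign}(u\cdot r)=\operatorname{sign}(u\cdot a),\qquad\text{and}\qquad u\cdot r=0\ \text{ or }\ |u\cdot r|\ge\theta .$$

Here $r$ plays the role of a location, and $a$ that of a slope.

For $\delta>0$, say that $a$ *$\delta$-fits* $p$ if, for all $u\in U$ and all $p'$ with $\|p'-p\|\le\delta$,

$$u\cdot a>0\Rightarrow u\cdot p'>0,\qquad\quad u\cdot a=0\Rightarrow |u\cdot p'|<1 .$$

Fix $h\in(0,1)$ and $Z\neq\varnothing$. Write $h^p=(h^{p_i})_{i\in Z}$ and $\min p=\min_{i\in Z}p_i$ for $p\in\mathbb R^Z$. Let $B\subset\mathbb R^Z$ be finite.

- A function on $\mathbb R^Z_{>0}$ is *$(\delta,B)$-adapted to $(r,a)$ at $h^p$* if at $h^p$ it has slopes in $\{b\in B:\ a+b\ \ \delta\text{-fits}\ \ r+p\}$.
- A *$(\delta,B)$-slice for $(r,a)$ on $Z$* is a continuous function $\Phi:\mathbb R^Z_{>0}\to[-h^\delta,h^\delta]$ that is $(\delta,B)$-adapted to $(r,a)$ at every $h^p$ with $|\min p|\le\delta$.

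Both properties persist when $\delta$ decreases or $B$ grows. We prove the following statement for $1\le k\le n$.

> $(*_k)$ For all $Z$ of size $k$, all $a\in\mathbb R^n$ and all $\theta>0$, there are $\delta,h_0>0$ and a finite set $B$ with this property: whenever $(r,a)$ is a $(k-1,\theta)$-pair and $h\le h_0$, there is a $(\delta,B)$-slice for $(r,a)$ on $Z$.

The essential point is that $\delta,h_0,B$ do not depend on $r$.

### 2.2 Extending a slice to all scales

**Lemma 6.** *Assume $(*_k)$, and let $Z$ have size $k$. Given $a,\theta,\delta_0$ and a finite set $B_0$, there are $\eta,h_0>0$ and a finite set $B$ such that the following holds. Let $(r,a)$ be a $(k,\theta)$-pair, let $h\le h_0$, and let $\Phi$ be a $(\delta_0,B_0)$-slice for $(r,a)$ on $Z$. Then there is a function $F$ on $\mathbb R^Z_{>0}$ that is $(\eta,B)$-adapted to $(r,a)$ everywhere and satisfies*

$$F=\Phi\ \text{ for }h^\eta\le|x|\le1,\qquad\quad |F-\Phi|\le h^\eta\ \text{ for }|x|\le1 .$$

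*Proof.* Call a quantity *uniform* if it depends only on $U,Z,a,\theta,\delta_0,B_0$. "For small $h$" means below a uniform threshold.

**Step 1: matching locations with slopes.** Put $e=\mathbf 1_Z$. For $u\in U_{k-1}$ with $u\cdot e\ne0$, define

$$t(u)=-\frac{u\cdot r}{u\cdot e},\qquad \tau(u)=-\frac{u\cdot a}{u\cdot e}.$$

Let $\Sigma$ consist of $0$ and all $t(u)$, and let $\Sigma'$ consist of $0$ and all $\tau(u)$. We have

$$t(u)-t(v)=-\frac{\big((v\cdot e)u-(u\cdot e)v\big)\cdot r}{(u\cdot e)(v\cdot e)},$$

and the same formula holds for $\tau$ with $a$ in place of $r$. Since $(r,a)$ is a $(k,\theta)$-pair, the rule $0\mapsto0$, $t(u)\mapsto\tau(u)$ is a well-defined increasing bijection $\Sigma\to\Sigma'$. For the same reason, distinct points of $\Sigma$ are at least a uniform $\theta_1>0$ apart.

The bijection pairs the components of $\mathbb R\setminus\Sigma$ with those of $\mathbb R\setminus\Sigma'$. Let $D$ consist of $\Sigma'$ and two chosen points in each component of $\mathbb R\setminus\Sigma'$. This finite set is uniform. Say that $\tau\in D$ *matches* $t\in\mathbb R$ if either $t\in\Sigma$ and $\tau$ is its image, or $t$ and $\tau$ lie in paired components.

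When $u\cdot e\neq0$,

$$u\cdot(r+te)=(u\cdot e)(t-t(u)),\qquad u\cdot(a+\tau e)=(u\cdot e)(\tau-\tau(u)).$$

When $u\cdot e=0$, the left sides equal $u\cdot r$ and $u\cdot a$. So there is a uniform $\mu>0$ with the following property: if $\tau$ matches $t$ and $\operatorname{dist}(t,\Sigma\setminus\{t\})\ge\rho>0$, then $(r+te,a+\tau e)$ is a $(k-1,\min(\theta,\mu\rho))$-pair.

Apply $(*_k)$ to the finitely many vectors $a+\tau e$, $\tau\in D$, first with $\rho=\theta_1$ to obtain $\delta_1$, and then with $\rho=\delta_1/2$ to obtain $\delta_2$. This gives a uniform finite set $B'\supseteq B_0$ and uniform numbers

$$0<\delta_1\le\min(\delta_0,\theta_1/2),\qquad 0<\delta_2\le\delta_1/2,$$

such that, for small $h$ and $\tau$ matching $t$, the pair $(r+te,a+\tau e)$ has

- a $(\delta_1,B')$-slice if $t\in\Sigma$;
- a $(\delta_2,B')$-slice if $\operatorname{dist}(t,\Sigma)\ge\delta_1/2$.

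**Step 2: a chain of scales.** Remove from $\mathbb R$ the open intervals of radius $\delta_1/2$ around the points of $\Sigma$. What remains consists of two half-lines and possibly some intervals of length at least $\delta_2$. Subdivide each into intervals with lengths in $[\delta_2/2,\delta_2]$. List all their endpoints, together with $\Sigma$, as

$$\dots<t_{-1}<t_0=0<t_1<\cdots .$$

Put $d_j=\delta_1$ if $t_j\in\Sigma$, and $d_j=\delta_2$ otherwise.

If neither $t_j$ nor $t_{j+1}$ is in $\Sigma$, let $s_j$ be their midpoint. Otherwise let $s_j\in(t_j,t_{j+1})$ be at distance $\delta_2/2$ from the one that is not in $\Sigma$. With $\gamma=\delta_2/4$, we have for all $j\in\mathbb Z$

$$\gamma\le s_j-t_j\le d_j-\gamma,\qquad \gamma\le t_j-s_{j-1}\le d_j-\gamma. \tag{3}$$

Choose $\tau_j\in D$ matching $t_j$ so that $\tau_{j+1}\neq\tau_j$ for all $j$. This is possible by alternating between the two chosen points in each component. Note that $\tau_0=0$.

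Let $\Phi_j$ be a $(d_j,B')$-slice for $(r+t_je,a+\tau_je)$, with $\Phi_0=\Phi$. Define $c_j$ by $c_0=0$ and $c_{j+1}-c_j=-(\tau_{j+1}-\tau_j)h^{s_j}$, and put

$$F_j(x)=\tau_j|x|+c_j+h^{t_j}\Phi_j(h^{-t_j}x).$$

Let $B=\{\tau e+b:\tau\in D,\ b\in B'\}$. The rescaling in the last term preserves slopes, so

$$F_j\text{ is }(\delta_2,B)\text{-adapted to }(r,a)\text{ at }h^p\quad\text{whenever }|\min p-t_j|\le d_j. \tag{4}$$

**Step 3: gluing.** By (3), for all $x$,

$$\Big|F_{j+1}(x)-F_j(x)-(\tau_{j+1}-\tau_j)\big(|x|-h^{s_j}\big)\Big|\le h^{t_j+d_j}+h^{t_{j+1}}\le2h^{s_j+\gamma}.$$

Let $E_j=\min(F_j,F_{j+1})$ if $\tau_{j+1}>\tau_j$, and $E_j=\max(F_j,F_{j+1})$ otherwise. The numbers $|\tau_{j+1}-\tau_j|$ have a uniform positive lower bound. Hence, for small $h$ and all $j$,

$$E_j=F_j\ \text{ for }|x|\ge2h^{s_j},\qquad\quad E_j=F_{j+1}\ \text{ for }|x|\le \tfrac12h^{s_j}.$$

Since $s_{j+1}-s_j\ge2\gamma$, for small $h$ the open shells

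$$O_j=\{x:\ 2h^{s_{j+1}}<|x|<\tfrac12h^{s_{j-1}}\}$$

cover $\mathbb R^Z_{>0}$, and only consecutive shells meet. On $O_j\cap O_{j+1}$ we have $E_j=F_{j+1}=E_{j+1}$. So setting $F=E_j$ on $O_j$ defines a continuous function.

Near a point $x=h^p$, the function $F$ is one of the $F_j$, or the minimum or maximum of two of them. Each index $j$ involved satisfies

$$\tfrac12h^{s_j}\le|x|\le2h^{s_{j-1}}.$$

Also $h^{\min p}\le|x|\le nh^{\min p}$. If $2nh^\gamma\le1$, these inequalities give $s_{j-1}-\gamma\le\min p\le s_j+\gamma$. By (3) and (4), $F$ is $(\delta_2,B)$-adapted at $x$.

**Step 4: comparison with $\Phi$.** For small $h$ we have $\frac12h^{s_{-1}}>1$. Thus $F=F_0=\Phi$ when $2h^{s_0}\le|x|\le1$.

If $|x|<2h^{s_0}$, then $|x|<2h^\gamma$ and $F(x)=F_j(x)$ for some $j\ge0$. Since $s_l\ge(2l+1)\gamma$ for $l\ge0$, a geometric series gives $c_j=O(h^\gamma)$, uniformly in $j\ge0$. The other two terms of $F_j(x)$, and $\Phi(x)$ itself, are also $O(h^\gamma)$ with uniform constants. So $\eta=\gamma/2$ works for small $h$. ∎

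### 2.3 Constructing slices

**Lemma 7.** *Statement $(*_k)$ holds for $1\le k\le n$.*

*Proof.* Assume $(*_l)$ for all $1\le l<k$, which is no assumption when $k=1$. Fix $Z,a,\theta$ as in $(*_k)$, and let $(r,a)$ be a $(k-1,\theta)$-pair. All constants, finite sets and thresholds for $h$ below are independent of $r$ and $h$.

We treat the nonempty sets $Y\subseteq Z$ in order of increasing size. For each, we show that

$$\Phi_Y(x)=\sum_{\varnothing\neq X\subsetneq Y}R_X(x_X)$$

is a slice for $(r,a)$ on $Y$. If $Y\ne Z$, we then construct a continuous function $R_Y$ on $\mathbb R^Y_{>0}$, a number $\eta_Y>0$ and a finite set $B_Y$ such that

1. $|R_Y|\le h^{\eta_Y}$, and $R_Y(x)=0$ for $|x|\ge h^{\eta_Y}$;
2. $\Phi_Y+R_Y$ is $(\eta_Y,B_Y)$-adapted to $(r,a)$ wherever $|x|<1$.

Suppose this has been done for all nonempty $X\subsetneq Y$. Choose $\eta>0$, at most all these $\eta_X$, with $\eta\|u\|_1<\min(\theta,1)$ for all $u\in U$. Then $a$ $\eta$-fits $r$. Put $\delta=\eta/2$. For small $h$,

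$$|\Phi_Y|\le2^nh^\eta\le h^\delta .$$

Let $x=h^p$ with $p\in\mathbb R^Y$ and $|\min p|\le\delta$. Put $X=\{i\in Y:p_i>\delta\}$. Then $X\subsetneq Y$ and $\|p-p_X\|\le\delta$. If $X'\subsetneq Y$ is not contained in $X$, then $|x_{X'}|\ge h^\delta>h^{\eta_{X'}}$, so $R_{X'}$ vanishes near $x_{X'}$. There are two cases.

- If $X=\varnothing$, then $\Phi_Y=0$ near $x$, and $a$ $\delta$-fits $r+p$.
- If $X\neq\varnothing$, then near $x$ the function $\Phi_Y$ equals $\Phi_X+R_X$ evaluated on the $X$-coordinates. For small $h$, $|x_X|\le nh^\delta<1$. By property 2, the slopes $b\in B_X$ at this point are such that $a+b$ $\eta$-fits $r+p_X$. Hence $a+b$ $\delta$-fits $r+p$.

So $\Phi_Y$ is a slice with parameter $\delta$ and slope set $\{0\}\cup\bigcup_{\varnothing\ne X\subsetneq Y}B_X$.

If $Y\neq Z$ has size $l$, then $l\le k-1$. Thus $(r,a)$ is an $(l,\theta)$-pair and $(*_l)$ holds. Lemma 6 extends $\Phi_Y$ to a function $F$. Put $R_Y=F-\Phi_Y$ for $|x|\le1$, and $R_Y=0$ otherwise. This function is continuous and has properties 1 and 2.

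The final case $Y=Z$ proves $(*_k)$. ∎

*Proof of Theorem 5.* The pair $(0,0)$ is an $(n,1)$-pair. Apply Lemmas 7 and 6 with $Z=\{1,\dots,n\}$. They give $\eta,h_0>0$ and a finite set $A$ such that, for each $h\le h_0$, some function $F$ is $(\eta,A)$-adapted to $(0,0)$ everywhere.

Suppose $a$ $\eta$-fits $p$. Then $u\cdot a>0$ implies $u\cdot p>\eta\|u\|_1$, and $u\cdot a=0$ implies $|u\cdot p|<1$. Choose $N_0\ge1$ with $2^{-N_0}\le h_0$ and $N_0\eta\|u\|_1\ge1$ for all $u\in U$. Take $h=L^{-N_0}$. At $x=h^p$ we have $x^u=L^{-N_0\,u\cdot p}$, which gives (2). ∎

## 3. The tropicalization of a class

Add an index $0$, with the conventions $x_0=1$ and $a_0=0$. Consider the polyhedral cone

$$\widehat P=\{(z_0,z)\in\mathbb R^{1+n}_{\ge0}:\ z-z_0x^0\in S\}.$$

Part (a) below is a form of the description of positive Bergman fans by flags [2].

**Lemma 8.**

*(a) A vector $a$ lies in $\operatorname{Trop}(P)$ if and only if, for each $c\in\mathbb R$, the set $\{i\in\{0,\dots,n\}:a_i\le c\}$ is the support of a vector in $\widehat P$.*

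*(b) There is $L_0=L_0(P)$ such that $a\in\operatorname{Trop}(P)$ whenever some $x\in P$ satisfies*

$$a_j>a_i\ \Rightarrow\ x_j<x_i/L_0\qquad(0\le i,j\le n). \tag{5}$$

*(c) Let $0\ne a\in\operatorname{Trop}(P)$, and let $\xi$ satisfy (1). As $s\to\infty$, the number $a\cdot\xi(s)$ tends to $0$ through positive values if $a\ge0$, and tends to $-\infty$ otherwise. In particular, $a\notin S^\perp$.*

*Proof.* Suppose the support condition holds. For each $c\in\{a_0,\dots,a_n\}$, choose $v^c\in\widehat P$ with support $\{i:a_i\le c\}$. Put $z(s)=\sum_ce^{-sc}v^c$. For $s\ge0$, each $e^{sa_i}z_i(s)$ lies between two positive constants. Hence $\xi(s)=(z_1(s),\dots,z_n(s))/z_0(s)$ lies in $P$ and satisfies (1).

Next let $g^1,\dots,g^q$ generate $\widehat P$. Let $\rho$ be the largest ratio between positive entries of one generator, and put $L_0=q\rho$. Assume (5), and write $(1,x)=\sum_l\lambda_lg^l$ with $\lambda_l\ge0$. For each $i$ choose $l(i)$ with $\lambda_{l(i)}g^{l(i)}_i\ge x_i/q$.

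Every $j$ in the support of $g^{l(i)}$ satisfies $x_j\ge x_i/L_0$, and therefore $a_j\le a_i$. So $\sum_{i:\,a_i\le c}g^{l(i)}$ has support exactly $\{i:a_i\le c\}$. Thus (5) implies the support condition, which proves (b). It also completes (a), because (1) implies (5) for $x=\xi(s)$ with $s$ large.

The limits in (c) are immediate from (1). They show that $a\cdot x$ is not constant on $P$. ∎

## 4. Proofs of Theorems 1 and 2

Let $e_1,\dots,e_n$ be the standard basis and put $e_0=0$. From now on, $U$ consists of the vectors $e_i-e_j$ with $0\le i,j\le n$ and $i\ne j$, together with all differences of distinct complexes of $G$.

Take $A$ and $N_0$ from Theorem 5. Let $\alpha$ and $\beta$ be the smallest and largest nonzero values of $|u\cdot a|$ for $u\in U$ and $a\in A$. Let $\#G$ be the number of reactions. Call $L$ *admissible* if

$$L\ge\max\big(2,\ L_0,\ 2\,\#G\,\beta K^2/\alpha\big).$$

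For admissible $L$, put $\Lambda=L^{N_0}$. Let $F$ be the function of Theorem 5, normalized by $F(1,\dots,1)=0$.

**Chain rule.** The function $F$ is locally Lipschitz, because on short segments it is continuous and piecewise affine with slopes from $A$. Let $x(t)$ be a locally Lipschitz curve, and let $t$ be a time at which both $x$ and $F\circ x$ are differentiable. One of the finitely many affine pieces at $x(t)$ agrees with $F$ at $x(t_m)$ for a sequence $t_m\to t$ with $t_m\neq t$. By continuity it also agrees with $F$ at $x(t)$. Hence, for almost every $t$,

$$\tfrac{d}{dt}F(x(t))=a\cdot\dot x(t)\quad\text{for some }a\in A_L(x(t)). \tag{6}$$

**Size of $F$.** For $a\in A_L(x)$ we have $|a_i|\le\beta$. Taking $u=\pm e_i$ in (2) gives

$$\begin{aligned}
x_i\le L&\Rightarrow a_i\ge0, &\qquad x_i\le1/\Lambda&\Rightarrow a_i\ge\alpha,\\
x_i\ge1/L&\Rightarrow a_i\le0, & x_i\ge\Lambda&\Rightarrow a_i\le-\alpha .
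\end{aligned}\tag{7}$$

Move the coordinates of $x$ to $1$ one at a time, and apply (6) and (7). This yields

$$\alpha\sum_i\operatorname{dist}\big(x_i,[1/\Lambda,\Lambda]\big)\ \le\ -F(x)\ \le\ \beta\sum_i\operatorname{dist}\big(x_i,[1/L,L]\big). \tag{8}$$

**Lemma 9.** *Let $L$ be admissible, $x\in P$ and $a\in A_L(x)$. Then $a\in\operatorname{Trop}(P)$. If $a$ is good and nonzero, then*

$$a\cdot f(t,x)\ge\frac{\alpha}{2K}\min_{y\to y'\in G}x^y>0 .$$

*Proof.* Condition (2) with $u=e_j-e_i$ gives (5), so $a\in\operatorname{Trop}(P)$.

Suppose $a$ is good and nonzero. By Lemma 8(c), some reaction vector is not orthogonal to $a$. By goodness, some reaction $z\to z'$ then has $a\cdot z'>a\cdot z$. Let $m$ be the largest value of $x^z$ over such reactions.

If $a\cdot y'<a\cdot y$ for a reaction $y\to y'$, goodness supplies one of these sources $z$ with $a\cdot(y-z)>0$. By (2), $x^y<x^z/L\le m/L$. Therefore

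$$a\cdot f(t,x)\ge \frac{\alpha m}{K}-\frac{\#G\,\beta Km}{L}\ge\frac{\alpha m}{2K}.\qquad∎$$

*Proof of Theorem 1(a).* Suppose every $a\ge0$ in $\operatorname{Trop}(P)$ with support $Z$ is good. There are $t_0<T$ and $\rho>0$ such that

$$t\ge t_0\ \text{ and }\ |x_Z(t)|\le\rho\quad\Longrightarrow\quad x_j(t)\ge\rho\ \text{ for all }j\notin Z .$$

Indeed, otherwise boundedness would give an ω-limit point whose zero set strictly contains $Z$.

Choose an admissible $L\ge\max(1/\rho,\sup_t\|x(t)\|)$, and consider the convex set

$$Q=\{x\in\mathbb R^n_{>0}:\ |x_Z|\le1/\Lambda,\ \ 1/L\le x_j\le L\text{ for }j\notin Z\}.$$

By (7), if $x\in Q$ and $a\in A_L(x)$, then $a_i\in[\alpha,\beta]$ for $i\in Z$, and $a_j=0$ for $j\notin Z$. This has two consequences.

First, by Lemma 9 and (6), $F(x(t))$ is nondecreasing while the trajectory is in $Q$.

Second, on $Q$ the function $F$ depends only on $x_Z$ and is Lipschitz. So it has a limit $c$ as $x_Z\to0$. Integrating along rays in the $Z$-coordinates gives

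$$\alpha|x_Z|\le F(x)-c\le\beta|x_Z|\qquad(x\in Q).$$

Put $\varepsilon=\min(1/\Lambda,|x_Z(t_0)|)$. Suppose $t>t_0$ and $|x_Z(t)|<\varepsilon$. Let $t'\in[t_0,t)$ be the last time before $t$ at which $|x_Z|=\varepsilon$. Since $1/\Lambda\le1/L\le\rho$, the trajectory lies in $Q$ throughout $[t',t]$. Hence

$$\beta|x_Z(t)|\ge F(x(t))-c\ge F(x(t'))-c\ge\alpha\varepsilon .$$

Thus $|x_Z(t)|\ge\alpha\varepsilon/\beta$ for all $t\ge t_0$. This contradicts the existence of an ω-limit point with zero set $Z$. ∎

*Proof of Theorem 1(b).* Suppose every vector of $\operatorname{Trop}(P)$ with a negative entry is good. Take any admissible $L$. By (6), (7) and Lemma 9, $F(x(t))$ is nondecreasing while $\|x(t)\|\ge\Lambda$.

Put $R=\max(\Lambda,\|x(0)\|)$. If $\|x(t)\|>R$, let $t'$ be the last time before $t$ at which $\|x\|=R$. By (8),

$$\alpha\big(\|x(t)\|-\Lambda\big)\le-F(x(t))\le-F(x(t'))\le\beta nR .$$

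So the trajectory is bounded. ∎

*Proof of Theorem 2.* In case (a) the trajectory is bounded by assumption, and in case (b) by Theorem 1(b). By Theorem 1(a) it has no boundary ω-limit point. It therefore lies in a compact subset of $P$, and $T=\infty$.

Put $C=\max(2,L_0,2\,\#G\,\beta/\alpha)$. Take $L=(C(K+M))^2$ in case (a), and $L=(CK)^2$ in case (b). Both $L$ and $\Lambda=L^{N_0}$ are admissible. In case (a), discard an initial time interval so that $\|x(t)\|\le L$. By (7), all vectors in $A_L(x(t))$ and $A_\Lambda(x(t))$ are then nonnegative. In both cases, Lemma 9 and the hypothesis show that all vectors in these two sets are good.

Suppose the trajectory never meets $[1/\Lambda,\Lambda]^n$. By (7), the vectors in $A_L(x(t))$ are nonzero. By Lemma 9 and compactness, $F(x(t))$ then increases at a rate bounded below by a positive constant. This contradicts $F\le0$. Hence $x(t_1)\in[1/\Lambda,\Lambda]^n$ for some $t_1$.

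Now let $\widetilde F\le0$ be the normalized potential for the parameter $\Lambda$ in place of $L$. By (8), $\widetilde F(x(t_1))=0$. By Lemma 9, $\widetilde F(x(t))$ is nondecreasing, so it vanishes for all $t\ge t_1$. Applying (8) again,

$$x(t)\in[\Lambda^{-N_0},\Lambda^{N_0}]^n\qquad(t\ge t_1).$$

This proves both parts with $N=2N_0^2$. ∎

A standard argument now extends Boros's existence theorem [3] for weakly reversible networks.

**Corollary 10.** *If every $a\in\operatorname{Trop}(P)$ is good and the rates are constant, then $P$ contains a steady state. In particular, this holds in every class of an endotactic network.*

*Proof.* A continuous self-map of $\mathbb R^d$ has a fixed point if all its orbits eventually stay in one compact set [10]. The class $P$ is homeomorphic to $\mathbb R^{\dim S}$. By Theorem 2(b), the time-$1/m$ map therefore has a fixed point in $P$ for every $m\ge1$. The orbits of these points lie in one compact subset of $P$, and $f$ has mean zero along each orbit over time $1/m$. Any limit point of the fixed points is thus a zero of $f$. ∎

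## 5. Every bad direction is an escape direction

We add fast reversible reactions that confine a trajectory near the curve $\xi$ without affecting $a\cdot x$. A reaction that makes $a$ bad then drives the trajectory along the curve.

*Proof of Theorem 3.* Badness, the signs of the entries of $a$, and membership in $\operatorname{Trop}(P)$ depend only on the signs of $u\cdot a$ for $u\in U$. For membership this follows from Lemma 8(a). If $G$ is an integer network, we may therefore assume that $a$ is rational.

Let $\xi$ satisfy (1), and let $\pi$ be the orthogonal projection onto $S$. A bad vector is nonzero, so $\pi a\neq0$ by Lemma 8(c). Choose a basis $w_1,\dots,w_d$ of $S\cap a^\perp$, where $d=0$ is allowed. Take it integral if $G$ is an integer network. Define

$$\Psi(x)=\sum_{l=1}^d\big(x^{w_l}+x^{-w_l}\big),\qquad g(x)=\sum_{l=1}^d\big(x^{w_l}-x^{-w_l}\big)w_l,\qquad \sigma(x)=-\frac{\pi a\cdot\log x}{\pi a\cdot\pi a}.$$

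Then $\partial_i\Psi=g_i/x_i$ and $a\cdot g=0$. By (1), $\Psi(\xi(s))$ is bounded and $\sigma(\xi(s))=s+O(1)$. Fix $\Psi_0>\sup_s\Psi(\xi(s))\ge2d$, and put

$$\Omega=\{x\in P:\ \Psi(x)\le\Psi_0,\ \sigma(x)\ge0\}.$$

**Step 1: the shape of $\Omega$.** We claim that

$$\sup_{x\in\Omega}\|\log x+\sigma(x)a\|<\infty. \tag{9}$$

We use a quantitative form of the classical uniqueness argument in Birch's theorem. There is a constant $C_1$ such that $\|v\|\le C_1\|\pi v\|$ whenever $v$ has the same sign vector as some element of $S$.

If not, there would be unit vectors $v_m$ with $\pi v_m\to0$, all with the sign vector of one $z\in S$. A limit point $v$ is a unit vector in $S^\perp$. But $v_iz_i>0$ whenever $v_i\ne0$, so $v\cdot z>0$. This is a contradiction.

For $x\in\Omega$, let $v=\log x-\log\xi(\sigma(x))$. It has the sign vector of $x-\xi(\sigma(x))\in S$. Its scalar products with $w_1,\dots,w_d,\pi a$ are bounded on $\Omega$, and these vectors form a basis of $S$. So $\pi v$ is bounded, and hence so is $v$. Together with (1), this proves (9).

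In particular, each set $\Omega\cap\{\sigma\le s\}$ is a compact subset of $P$.

**Step 2: rates for $G$.** Since $a$ is bad, there is a reaction $y\to y'$ with $a\cdot y'<a\cdot y$ such that every reaction $z\to z'$ with $a\cdot z'>a\cdot z$ has $a\cdot z\ge a\cdot y$. For these sources $z$, the ratio $x^z/x^y$ is bounded on $\Omega$, by (9).

Give $y\to y'$ rate $1$, and give all other reactions a sufficiently small positive rate. The resulting vector field $f$ satisfies $a\cdot f<0$ on $\Omega$.

**Step 3: the extension.** By (9), there is $\ell\ge0$ such that $x_i$ and $|f_i(x)|/x_i$ are $O(e^{\ell\sigma(x)})$ on $\Omega$ for all $i$. Choose $q\in\mathbb Z^n$ with $a\cdot q\ge2\ell$. Choose $m\in\mathbb Z^n_{\ge0}$ so large that $b=m+q$ and all $m\pm w_l$ are nonnegative.

Translate $G$ by $b$, and add the pairs $m-w_l\rightleftharpoons m+w_l$, with rate $\lambda/2$ in each direction. If two reactions coincide, add their rates. The resulting system is

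$$\dot x=x^bf(x)-\lambda x^mg(x).$$

On $\Omega$ it satisfies $a\cdot\dot x=x^b\,a\cdot f<0$.

On the set $\{\Psi=\Psi_0\}$, the vector $(w_l\cdot\log x)_l$ ranges over a compact set not containing $0$. The $w_l$ are independent, so $\|g\|$ is bounded above and away from zero there. By (9), $x^{-q}$ is at least a positive multiple of $e^{2\ell\sigma(x)}$ on $\Omega$. Thus on $\Omega\cap\{\Psi=\Psi_0\}$,

$$x^{-b}\,\dot\Psi=\sum_i\frac{g_if_i}{x_i}-\lambda x^{-q}\sum_i\frac{g_i^2}{x_i}\le(C_2-\lambda C_3)\,e^{\ell\sigma(x)},$$

where $C_2,C_3>0$ do not depend on $\lambda$. Fix $\lambda>C_2/C_3$, so that $\dot\Psi<0$ on this set. If $d=0$, the set is empty and nothing is needed.

**Step 4: escape.** Let $\mu$ be the minimum of $a\cdot x$ on the compact set $\Omega\cap\{\sigma=0\}$, with $\mu=+\infty$ if that set is empty. If $a\ge0$, then $\mu>0$. By Lemma 8(c), for large $s$ the point $x(0)=\xi(s)$ satisfies

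$$a\cdot x(0)<\mu,\qquad \sigma(x(0))>0,\qquad \Psi(x(0))<\Psi_0 .$$

Its trajectory stays in $\{\sigma>0,\ \Psi<\Psi_0\}$. Indeed, at a first exit time we cannot have $\sigma=0$, because $a\cdot x$ has decreased. We cannot have $\Psi=\Psi_0$ either, because $\dot\Psi<0$ there.

Suppose $\sigma(x(t))$ does not tend to $\infty$ as $t\to T$. Then the trajectory has an ω-limit point $x^*\in\Omega$, and so $T=\infty$. The decreasing function $a\cdot x(t)$ converges to $a\cdot x^*$. The solution through $x^*$ consists of ω-limit points, so $a\cdot x$ is constant along it. This contradicts $a\cdot\dot x<0$ at $x^*$.

Hence $\sigma(x(t))\to\infty$, and (9) gives the stated behaviour of every coordinate. ∎

*Proof of Corollary 4.* A vector that is good for $G$ is good for every reversible extension. Translation changes none of the comparisons in the definition, and for a reaction in $H$ its reverse serves as $z\to z'$.

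Sufficiency in the four rows now follows from Theorems 1 and 2. For the second row, note that a zero set containing $J$ lies in a maximal zero set. Necessity in each row follows from Theorem 3. ∎

The extensions cannot be omitted from Corollary 4. The network $0\rightleftharpoons X_1$, $X_1\to X_1+X_2$, $X_2\to0$ has the bad vector $(-1,-1)$. Its $K$-systems $\dot x_1=\kappa_1-\kappa_2x_1$, $\dot x_2=\kappa_3x_1-\kappa_4x_2$ are nevertheless permanent.

## 6. Comparison with positive transversality

We recall the definitions of [8] for an integer network $G$.

A nonempty set $Z$ is a *siphon* if $y'_Z\neq0$ implies $y_Z\neq0$ for every reaction $y\to y'$. It is *relevant* if it does not contain the support of a nonzero nonnegative vector of $S^\perp$.

Let $G_Z$ be the union of the linkage classes that contain a reaction with $y_Z\ne y'_Z$. Let $\Pi_Z$ be the convex hull of its complexes. For $b\in\mathbb R^Z$, let $\Gamma(b)$ be the face of $\Pi_Z$ on which $b\cdot y_Z$ is minimal.

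Let $S_Z$ be the projection of $S$ to $\mathbb R^Z$. A vector $b$ lies in $\operatorname{Trop}^+(S_Z)$ if, for every nonzero $v\in S_Z^\perp$ of minimal support, the minimum of $b$ over that support is attained both at a positive entry and at a negative entry of $v$.

A siphon $Z$ is *positively transverse* if each face $\Gamma$ of $\Pi_Z$ satisfies at least one of the following:

1. $\Gamma\ne\Gamma(b)$ for all $b\in\mathbb R^Z_{>0}$;
2. some reaction of $G_Z$ has its source in $\Gamma$ and its product outside $\Gamma$;
3. $\Gamma\not\subseteq\Gamma(b)$ for all nonzero $b\ge0$ in $\operatorname{Trop}^+(S_Z)$.

The network is *positively transverse* if all its relevant siphons are.

**Proposition 11.** *Let $G$ be an integer network, and let $a\ge0$ be a bad vector in $\operatorname{Trop}(P)$. Then the support $Z$ of $a$ is a relevant siphon that is not positively transverse.*

*Proof.* A curve $\xi$ satisfying (1) is bounded, so as $s\to\infty$ it has a limit point $x^*\in x^0+S$. This point has $x^*_Z=0$. Hence $\xi(s)_Z=(\xi(s)-x^*)_Z\in S_Z$.

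Thus $\sum_{i\in Z}v_i\xi_i(s)=0$ for every nonzero $v\in S_Z^\perp$. By (1), the terms of largest order must include both signs. It follows that $a_Z\in\operatorname{Trop}^+(S_Z)$, and that no nonzero nonnegative vector of $S^\perp$ is supported in $Z$. Also $S_Z\ne0$, so $G_Z\neq\varnothing$.

If $Z$ is not a siphon, some reaction $z\to z'$ has $a\cdot z=0<a\cdot z'$. Every reaction with $a\cdot y'<a\cdot y$ has $a\cdot y>0$. Then $a$ is good, a contradiction. So $Z$ is a relevant siphon.

Suppose $Z$ is positively transverse. Conditions 1 and 3 fail for $\Gamma=\Gamma(a_Z)$, so condition 2 gives a reaction $z\to z'$ with $z\in\Gamma$ and $a\cdot z'>a\cdot z$. Every reaction with $a\cdot y'<a\cdot y$ belongs to $G_Z$, and hence satisfies $a\cdot y>a\cdot y'\ge a\cdot z$. Again $a$ is good, a contradiction. ∎

By Proposition 11, Theorem 2(a) contains the main theorem of [8]. Theorem 1(a) contains its local form, which says that a positively transverse siphon is never a maximal zero set of ω-limit points. The following example shows that the improvement is strict.

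**Example 12.** Consider the network

$$2X+E\to C\to Y+E,\qquad Y\to3X\to2X,\qquad X\rightleftharpoons W .$$

Here $\dim S=4$, and the only conservation law is $x_E+x_C$.

*It is not positively transverse.* The set $Z=\{X,W,Y,C\}$ is a relevant siphon with $S_Z=\mathbb R^Z$. The vector $(b_X,b_W,b_Y,b_C)=(1,1,2,2)$ selects the edge joining $X$ and $W$, and no reaction leaves this edge.

*It is not lower endotactic,* and hence neither endotactic nor weakly reversible. Take $(a_X,a_W,a_Y,a_E,a_C)=(0,0,1,2,2)$, and call $a\cdot y$ the height of a complex $y$. The reaction $Y\to3X$ descends from height $1$. The only ascending reaction is $C\to Y+E$, which starts at height $2$.

*Every $K$-system is permanent on every class.* The conservation law forces $\min(a_E,a_C)=0$ for $a\in\operatorname{Trop}(P)$. We check that every such $a$ is good. The reversible pair satisfies the required condition by itself, so consider the other four reactions.

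- If $a_E=0$, their heights form the closed cycle $2a_X\to a_C\to a_Y\to3a_X\to2a_X$. If any step descends, some step ascends from the minimum height.
- If $a_E>0=a_C$ and $a_X<0$, then $3X\to2X$ ascends from height $3a_X$. Every descending reaction starts higher.
- If $a_E>0=a_C$ and $a_X\ge0>a_Y$, then $Y\to3X$ ascends from a negative height. The other three sources have nonnegative height.
- If $a_E>0=a_C$ and $a_X,a_Y\ge0$, then $C\to Y+E$ ascends from height $0$. Every descending reaction starts at a positive height.

Theorem 2(b) therefore applies.
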